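\documentclass[10pt,journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,algorithm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\newcommand{\Ent}{\mathbf H}
\newcommand{\X}{\mathsf X}
\newcommand{\V}{\mathsf V}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\TV}{\operatorname{TV}}

\begin{document}
\title{Reed-Solomon Codes over $GF(2^m)$ Achieve Capacity under Algebraic Soft-Decision Decoding in Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Transmission of Reed-Solomon codes over binary memoryless symmetric channels is studied. It is proved that every Reed-Solomon code over $GF(2^m)$ of length $N=2^{m(1-o(1))}$ can be decoded reliably at every fixed rate below capacity. The evaluation points, the column multipliers and the basis used for each symbol are arbitrary. The decoder runs in time $\exp(N^{1-c})$, where $c>0$ depends on the channel and the rate. It interpolates with hidden derivatives and assigns multiplicities that are sums of bit-level log-likelihoods. The factorization step of algebraic decoding, which is obstructed in characteristic two, is replaced by a comparison of interpolation degrees with those of a simulated noise word. The polynomial Freiman-Ruzsa theorem converts each comparison into linear information about the message.
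\end{abstract}

\section{Introduction}

Most Reed-Solomon (RS) codes in use are defined over $GF(2^m)$ and are transmitted one bit at a time. The receiver has a reliability value for every bit, and a long line of work has tried to exploit these values. It includes generalized minimum distance decoding \cite{forney}, Chase decoding \cite{chase}, and the algebraic soft-decision decoding (ASD) of Koetter and Vardy \cite{kv}, which builds on Guruswami and Sudan \cite{gs}. Jiang and Narayanan \cite{jn} designed multiplicity assignment strategies (MAS) for ASD at the bit level and determined their decoding regions. They also observed a large gap between ASD and the maximum likelihood (ML) performance of an RS ensemble, which lies close to capacity.

This gap grows with the code length. On a binary symmetric channel with fixed crossover probability $p$, only a fraction $(1-p)^m$ of the symbols arrive intact. The rate guaranteed by the Koetter-Vardy analysis is $(1-2p(1-p))^m$, which tends to zero. The regions of \cite{jn} contain $O(N)$ bit errors and erasures, while the channel makes about $pNm$ errors. Two basic questions therefore arise. Does a given long RS code achieve capacity at the bit level, even under ML decoding? If so, can it be decoded much faster than by exhaustive search? Exact ML decoding of RS codes is NP-hard in general \cite{gv}.

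Earlier answers to the first question average over an ensemble. Retter \cite{retter} computed the average binary weight enumerator of generalized RS codes, and Zheng and Ma \cite{zm} proved a coding theorem for the generalized RS ensemble. Such results do not identify a good code. The capacity theorems for Reed-Muller codes \cite{kudekar,rp,as} use a permutation group that is doubly transitive on the transmitted bits, and a binary image of an RS code need not have any such symmetry.

On the algorithmic side, Brakensiek, Chen, Putterman, Zhang and Zheng \cite{bcpzz} recently introduced interpolation with hidden derivatives. They list decode RS codes of large characteristic up to list-decoding capacity in polynomial time; see also \cite{jeronimo,hks}. Their decoder ends by solving a differential equation \cite{kopparty}, and this step needs large characteristic. The restriction is real: in characteristic two, lists can be superpolynomial just beyond the Johnson radius \cite{agg,zhu}. Moreover, a fixed binary channel leaves $2^{\Omega(m)}$ plausible values for each symbol, whereas the list recovery theorem of \cite{jeronimo} allows a bounded number.

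In this paper, both questions are answered for every RS code of nearly full length and every binary memoryless symmetric (BMS) channel. To our knowledge, the answer is new even for ML decoding of the standard primitive codes on the binary symmetric channel. The decoder maintains a binary subcode, together with a list of its cosets that contains the message, and shrinks the subcode repeatedly. The interpolation step develops the method of \cite{bcpzz}. The shrinking step rests on the polynomial Freiman-Ruzsa (PFR) theorem of Gowers, Green, Manners and Tao \cite{ggmt}, which was applied to Reed-Muller codes in a different way in \cite{assv}.

Section~\ref{sec:prelim} fixes notation and states the main result. Section~\ref{sec:mas} presents the MAS and bounds the interpolation degree on an arbitrary binary subcode. Section~\ref{sec:profile} shows how interpolation degrees reveal linear information about the message. The decoder is described and analyzed in Section~\ref{sec:alg}, and Section~\ref{sec:concl} concludes. Two proofs are deferred to the appendices.

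\section{Reed-Solomon Codes and Bit-level Soft Information}
\label{sec:prelim}

Logarithms and entropies are to base 2, and $\ln$ is the natural logarithm.

\subsection{Binary Images of Reed-Solomon Codes}

Let $q=2^m$ and $\F=GF(q)$. Let $\gamma_1,\dots,\gamma_N\in\F$ be distinct, and let $\mathcal P$ be the space of message polynomials $g\in\F[X]$ of degree less than $K$. For each $j$, fix a $GF(2)$-linear bijection $\varphi_j:\F\to GF(2)^m$, called a \emph{labeling}. The message $g$ is sent as the $Nm$ bits
\[
\bigl(\varphi_1(g(\gamma_1)),\dots,\varphi_N(g(\gamma_N))\bigr).
\]
This binary code has rate $K/N$ and minimum distance at least $N-K+1$. Column multipliers can be absorbed into the labelings, so the definition covers cyclic, extended, shortened and generalized RS codes in any bases.

\subsection{Main Result}

Let $W$ be a BMS channel of capacity $C$. We assume that the decoder can simulate one use of $W$, and can quantize the likelihood ratio of one output, at unit cost.

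\begin{thm}\label{thm:main}
Fix $W$, $\varepsilon>0$, $\theta\in(0,1]$ and $R\in(0,1)$ with
\begin{equation}\label{eq:rate}
R<1-\frac{1-C}{\theta}.
\end{equation}
There are $c>0$, $N_0$ and a randomized decoder with the following property. Take any RS code over $GF(2^m)$ with $N\ge\max\{N_0,2^{\theta m}\}$ and $K\le RN$, any labelings, and any message. Then the decoder runs in time at most $\exp(N^{1-c})$ and has block error probability at most $\exp(-N^{1-\varepsilon})$.
\end{thm}

\begin{cor}\label{cor:main}
Every sequence of RS codes over $GF(2^m)$ with $N\to\infty$ and $(\log N)/m\to1$, under any labelings, has vanishing block error probability on every BMS channel whose capacity exceeds the limiting rate. This holds for the decoder of Theorem~\ref{thm:main}, and hence for ML decoding.
\end{cor}
\begin{IEEEproof}
Choose $R$ between the limiting rate and $C$. Then \eqref{eq:rate} holds for $\theta<1$ close to 1.
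\end{IEEEproof}

Below, constants may depend on $W,\varepsilon,\theta,R$, and $N$ is sufficiently large. Note that $\log N\le m\le\theta^{-1}\log N$.

\subsection{Quantization of the Channel Output}
\label{sec:quant}

For an even integer $A$, let $\mathcal Y=\{1/A,\dots,(A-1)/A\}$. Given an output of $W$, compute the posterior probability $\pi$ that the input was 0 under a uniform prior. Round $\pi$ towards $1/2$ to an element $y\in\mathcal Y$, and put
\[
\omega(0|y)=y,\qquad \omega(1|y)=1-y.
\]
Since $-\log y\le\max\{1,-\log\pi\}$, dominated convergence shows that the mean of $-\log y$ under input 0 tends to $1-C$ as $A\to\infty$.

The decoder also \emph{garbles} the quantized outputs. Each one is independently replaced, with probability $\delta_0>0$, by a uniform element of $\mathcal Y$. The replaced values are saved for the final decision. Let $h$ be the mean of $-\log y$ under input 0 after garbling. Garbling adds at most $\delta_0\log A$ to this mean, so by \eqref{eq:rate} we can fix $A$ and $\delta_0$ with $R+h/\theta<1$. Then fix $0<\alpha<\min\{\varepsilon,1\}/7$ so small that
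\begin{equation}\label{eq:kappa}
\theta_1=\theta(1-6\alpha),\qquad \kappa=1-R-h/\theta_1>0,
\end{equation}
and set
\begin{equation}\label{eq:params}
Q=\lfloor N^{1-5\alpha}\rfloor,\qquad d=\lceil3Q\log Q\rceil,\qquad \Delta=QN^{1-2\alpha}.
\end{equation}
Thus $\theta_1m\le\log Q\le m$ and $d\le4Qm$.

A \emph{word} is an array $\underline y=(y_{j,k})\in\mathcal Y^{N\times m}$. A \emph{noise word} is the random garbled output when the zero message is sent. For $g\in\mathcal P$, let $\underline y\oplus g$ be obtained by replacing $y_{j,k}$ with $1-y_{j,k}$ wherever the binary image of $g$ has a one. By symmetry of the channel, if $g$ is sent and $\underline y$ is the garbled output, then $\underline y\oplus g$ is a noise word.

\subsection{Hidden Derivatives}

The Hasse derivatives $g^{[a]}$ are defined by $g(X+T)=\sum_ag^{[a]}(X)T^a$. They satisfy
\begin{equation}\label{eq:taylor}
g^{[a]}(\gamma+T)=\sum_{i\ge0}\binom{a+i}{a}g^{[a+i]}(\gamma)T^i.
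\end{equation}
Following \cite{bcpzz}, we interpolate with polynomials $\A\in\F[X,Y_0,\dots,Y_{d-1}]$ and write
\[
\A[g]=\A\bigl(X,g(X),g^{[1]}(X),\dots,g^{[d-1]}(X)\bigr).
\]
Let $\operatorname{wdeg}\A$ be the $(1,K,\dots,K)$-weighted degree. Then $\deg\A[g]\le\operatorname{wdeg}\A$ for all $g\in\mathcal P$.

\section{Multiplicity Assignment for Binary Subcodes}
\label{sec:mas}

A \emph{subcode} is a $GF(2)$-subspace $B\subseteq\mathcal P$. Its symbol spaces, their dimensions and their average dimension are
\[
V_j=\{g(\gamma_j):g\in B\},\qquad v_j=\dim_{GF(2)}V_j,\qquad \bar v(B)=\frac1N\sum_jv_j.
\]

\subsection{The Proposed Multiplicity Assignment Strategy}

For each $j$, fix a set $I_j$ of $v_j$ bit positions that is an information set of $\varphi_j(V_j)$.

\emph{Proposed MAS}: Given a word $\underline y$, assign to $x\in V_j$ the multiplicity
\begin{equation}\label{eq:mas}
M_j(x)=Qm^3+\lfloor Q\log p_j(x)\rfloor,\qquad p_j(x)=\prod_{k\in I_j}\omega\bigl(\varphi_j(x)_k\,\big|\,y_{j,k}\bigr).
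\end{equation}

Since $I_j$ is an information set, $p_j$ is a probability distribution on $V_j$. Also $0\le M_j(x)\le Qm^3$. The \emph{score} of $g\in B$ is $\sum_jM_j(g(\gamma_j))$. For a noise word, the mean score $\bar S$ of the zero message satisfies
\begin{equation}\label{eq:meanscore}
\bar S\ge NQm^3-N-Qh\sum_jv_j.
\end{equation}

\begin{defn}
A polynomial $\A$ is an \emph{interpolant} for $(B,\underline y)$ if $(X-\gamma_j)^{M_j(g(\gamma_j))}$ divides $\A[g]$ for every $g\in B$ and every $j$.
\end{defn}

As in conventional ASD, an interpolant vanishes on every $g\in B$ whose score exceeds its weighted degree.

\subsection{Interpolation Degree}

We need an interpolant of low degree that does not vanish on all of $B$. We therefore count monomials by their rank as functions on $B$. The use of a weight on derivative orders follows \cite{bcpzz}.

\begin{thm}\label{thm:interp}
For every subcode $B$ there is an integer $u\ge0$ with the following property. Put $\mu_j=\max\{u,\min\{v_j,\log Q\}\}$. For every word $\underline y$ there is an interpolant $\A$ for $(B,\underline y)$ such that $\A[g]\ne0$ for some $g\in B$, and
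\begin{equation}\label{eq:interp}
\operatorname{wdeg}\A\le NQm^3+Q\Bigl(Ku-\sum_j\mu_j+N\bigl(6+2\log(u+2)\bigr)\Bigr).
\end{equation}
\end{thm}

\begin{IEEEproof}
Allow for the moment all variables $Y_0,Y_1,\dots$. The \emph{energy} of a monomial $Y_{a_1}\cdots Y_{a_t}$ is $\sum_k(a_k+1)$, and its \emph{length} is $t$. It defines the function $g\mapsto\prod_kg^{[a_k]}(X)$ from $B$ to $\F(X)$. Let $r(e)$ be the dimension over $\F(X)$ of the span of these functions for energy at most $e$. Thus $r(e)=0$ for $e<0$, $r(0)=1$, and $r(e)\le|B|$. Choose an integer $E\ge0$ that maximizes $2^{-E/Q}r(E)$, and put $r=r(E)$. Then
\begin{equation}\label{eq:growth}
r(E+i)\le2^{i/Q}r\qquad\text{for every integer }i.
\end{equation}
We will also use $2^{1/Q}-1\ge1/(2Q)$.

\emph{1) Choice of monomials.} Among the monomials $\prod_aY_a^{e_a}$ of energy at most $E$, discard those with $e_a(a+1)>d$ for some $a$. The monomials divisible by $Y_a^t$ span a space of dimension at most $r(E-t(a+1))$. By \eqref{eq:growth}, the discarded monomials span a space of dimension at most
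\[
rd\,2^{-d/Q}+r\sum_{a\ge d}2^{-(a+1)/Q}\le r(d+2Q)Q^{-3}\le r/2.
\]
Hence at least $r/2$ of the remaining monomials are linearly independent on $B$. They involve only $Y_0,\dots,Y_{d-1}$, and their lengths are at most $d(1+\ln d)\le Qm^3$.

Since $\sum_{u\ge0}1/((u+1)(u+2))=1$, there is an integer $0\le u\le m^3$ such that at least $r/(2(u+2)^2)$ of these independent monomials have length in $[uQ,(u+1)Q)$. Call this set $\mathcal M$. We look for
\[
\A_0=\sum_{P\in\mathcal M}c_P(X)P,\qquad \deg c_P\le NQ.
\]
There are more than $NQ|\mathcal M|$ unknowns over $\F$. Any nonzero choice of them gives $\A_0[g]\ne0$ for some $g\in B$.

\emph{2) Cost of one order of vanishing.} Fix $j$, $x\in V_j$ and $i\ge0$. Let $B_x=\{g\in B:g(\gamma_j)=x\}$. Regard the coefficient of $T^i$ in $\A_0[g](\gamma_j+T)$ as a function of $g\in B_x$. As $\A_0$ varies, these functions span an $\F$-space $\Omega$. We claim that
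\begin{equation}\label{eq:cost}
\dim\Omega\le r\,2^{i/Q+1-\mu_j}.
\end{equation}
By \eqref{eq:taylor}, each function in $\Omega$ is a combination of products
\begin{equation}\label{eq:prod}
\prod_kg^{[a_k+i_k]}(\gamma_j),\qquad \prod_kY_{a_k}\in\mathcal M,\quad \sum_ki_k\le i.
\end{equation}
We bound their span in two ways.

First, let $U(e)$ be the span of the monomials of energy at most $e$, evaluated at $X=\gamma_j$, as functions from $B$ to $\F$. Specializing $X$ cannot increase rank, so $\dim U(e)\le r(e)$. The space $U(e)$ is invariant under translation by elements of $B$. Its restrictions to the classes $B_{x'}$, $x'\in V_j$, therefore have a common dimension $t(e)$. Select $Q'=\min\{2^{v_j},Q\}$ of these classes. Lagrange polynomials of degree less than $Q'$ in $g(\gamma_j)$ separate them, and multiplying by such a polynomial adds less than $Q$ to the energy. Hence $Q't(e)\le\dim U(e+Q)$. The products \eqref{eq:prod} have energy at most $E+i$, so
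\begin{equation}\label{eq:cost1}
\dim\Omega\le t(E+i)\le r(E+i+Q)/Q'\le r\,2^{i/Q+1}/Q'.
\end{equation}

Second, fix $g_0\in B_x$ and write each $g\in B_x$ as $g_0+b$, where $b=(X-\gamma_j)f$. Then
\[
g(\gamma_j)=x,\qquad g^{[a]}(\gamma_j)=g_0^{[a]}(\gamma_j)+f^{[a-1]}(\gamma_j)\quad(a\ge1).
\]
Monomials in $\mathcal M$ have length at least $uQ$, so $\sum_k(a_k+i_k)\le E-uQ+i$ in \eqref{eq:prod}. Thus each product is a combination of monomials in the derivatives of $f$, of energy at most $E-uQ+i$, evaluated at $\gamma_j$. By the Leibniz rule, $f^{[a]}$ is a fixed $\F(X)$-linear combination of $b^{[0]},\dots,b^{[a]}$. Since $b\in B$, the monomials in the derivatives of $f$ of energy at most $e$ have rank at most $r(e)$ over $\F(X)$. Specializing $X$ gives
\begin{equation}\label{eq:cost2}
\dim\Omega\le r(E-uQ+i)\le r\,2^{i/Q-u}.
\end{equation}
The bounds \eqref{eq:cost1} and \eqref{eq:cost2} prove \eqref{eq:cost}.

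\emph{3) Counting the constraints.} Put $\Lambda=3+2\log(u+2)$ and $n_j=Qm^3-\lfloor Q(\mu_j-\Lambda)\rfloor\ge0$. For $g\in B_x$, require $\A_0[g]$ to vanish at $\gamma_j$ to order at least
\[
M_j(x)-n_j\le Q\bigl(\log p_j(x)+\mu_j-\Lambda\bigr).
\]
A nonpositive order imposes nothing. Summing \eqref{eq:cost} over $0\le i<M_j(x)-n_j$ shows that this requirement imposes at most $4Qr\,2^{-\Lambda}p_j(x)$ linear constraints. Since $\sum_xp_j(x)=1$, the total over all $j$ and $x$ is at most
\[
4NQr\,2^{-\Lambda}=\frac{NQr}{2(u+2)^2}\le NQ|\mathcal M|.
\]
A nonzero solution exists. Then $\A=\A_0\prod_j(X-\gamma_j)^{n_j}$ is an interpolant. Its weighted degree is at most $NQ+K(u+1)Q+\sum_jn_j$, which implies \eqref{eq:interp}.
\end{IEEEproof}

\begin{cor}\label{cor:gap}
There is a constant $v_0$ such that, if $\bar v(B)\ge v_0$, then for every word there is an interpolant of weighted degree at most $\bar S-2QN$ that does not vanish on all of $B$.
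\end{cor}
\begin{IEEEproof}
We have $\mu_j\ge u$ and $\mu_j\ge\theta_1v_j$. By \eqref{eq:kappa},
\[
\mu_j-hv_j-Ru\ge\kappa\mu_j\ge\kappa(u+\theta_1v_j)/2.
\]
Subtracting \eqref{eq:interp} from \eqref{eq:meanscore} gives
\[
\frac{\bar S-\operatorname{wdeg}\A}{QN}\ge\frac{\kappa\theta_1\bar v(B)}2-\sup_{u\ge0}\Bigl(7+2\log(u+2)-\frac{\kappa u}2\Bigr).
\]
The supremum is finite, so the right side is at least 2 for a large enough $v_0$.
\end{IEEEproof}

\subsection{Subcodes with Small Symbol Spaces}

The subcodes not covered by Corollary~\ref{cor:gap} are small enough to enumerate.

\begin{lem}\label{lem:small}
There is a constant $c_2>0$ such that every subcode with $\bar v(B)<v_0$ has $\dim_{GF(2)}B\le N^{1-c_2}$.
\end{lem}
The proof is in Appendix~\ref{app:small}.

\section{Linear Information from Interpolation Degrees}
\label{sec:profile}

Corollary~\ref{cor:gap} gives a nontrivial differential equation that the transmitted message is likely to satisfy. In characteristic two, such an equation may have exponentially many solutions. Instead of solving it, we record the degree at which each local behavior of the message is excluded.

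\subsection{The Interpolation Profile}

For $\beta\in GF(q^3)\setminus\{\gamma_1,\dots,\gamma_N\}$, define the $GF(2)$-linear map
\[
J_\beta g=\bigl(g^{[0]}(\beta),\dots,g^{[d-1]}(\beta)\bigr).
\]
The space $G=J_\beta(B)$ has dimension at most $3md\le12Qm^2\le N$.

\begin{defn}
The \emph{profile} of a word $\underline y$, with respect to $B$ and $\beta$, is the function on $G$ given by
\[
\Phi_{\underline y}(s)=\min\{\operatorname{wdeg}\A:\ \A\text{ is an interpolant for }(B,\underline y),\ \A(\beta,s)\ne0\}.
\]
\end{defn}

\begin{lem}\label{lem:profile}
The profile has the following properties.
\begin{enumerate}
\item For $g\in B$, the value $\Phi_{\underline y}(J_\beta g)$ is at least the score of $g$ and at most $NQm^3$.
\item For $b\in B$, we have $\Phi_{\underline y\oplus b}(s)=\Phi_{\underline y}(s+J_\beta b)$.
\item Changing the $m$ outputs of one symbol changes each $\Phi_{\underline y}(s)$ by at most $2Qm\log A$.
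\item The whole profile can be computed in time $2^{O(Qm^4)}$.
\end{enumerate}
\end{lem}
\begin{IEEEproof}
1) If $\A(\beta,J_\beta g)\ne0$, then $\A[g]\neq0$, so its degree is at least its number of zeros. For the upper bound take $\A=\prod_j(X-\gamma_j)^{Qm^3}$.

2) The substitution $Y_a\mapsto Y_a+b^{[a]}(X)$ preserves weighted degree. It maps the interpolants for $\underline y$ bijectively to those for $\underline y\oplus b$.

3) A change in symbol $j$ alters each $M_j(x)$ by at most $L=\lceil Qm\log A\rceil$. Multiplying by $(X-\gamma_j)^L$ turns an interpolant for either word into one for the other. This factor is nonzero at $\beta$.

4) There are $2^{O(Qm^2)}$ monomials of weighted degree at most $NQm^3$. The constraint at $\gamma_j$ depends on $g$ only through $(g^{[a]}(\gamma_j))_{a<d+Qm^3}$. This vector ranges over a binary space of size $2^{O(Qm^4)}$, which can be listed. For each degree bound, find a basis of the interpolants by Gaussian elimination and evaluate it at every $(\beta,s)$.
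\end{IEEEproof}

\subsection{Concentration of the Profile}

Call a word $\underline z$ \emph{typical for $B$} if two conditions hold. First, for all $\beta$ and $s$, the value $\Phi_{\underline z}(s)$ is within $\Delta$ of its mean over noise words. Second, the score of the zero message is at least $\bar S-\Delta$.

\begin{lem}\label{lem:typical}
For each subcode $B$, a noise word is typical with probability at least $1-\exp(-N^{1-5\alpha})$. If $\underline z$ is typical and $\bar v(B)\ge v_0$, then for some $\beta$,
\begin{equation}\label{eq:osc}
\max_s\Phi_{\underline z}(s)-\min_s\Phi_{\underline z}(s)\ge QN.
\end{equation}
\end{lem}
\begin{IEEEproof}
Apply McDiarmid's bounded differences inequality \cite{mcd} to the $N$ independent symbols. By Lemma~\ref{lem:profile}, each single condition fails with probability at most $2\exp(-N^{1-4\alpha}/(2m^2\log^2A))$. There are $2^{O(Qm^2)}$ conditions, and $Q\le N^{1-5\alpha}$. The union bound proves the first claim.

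Now take $\A$ from Corollary~\ref{cor:gap} and $g\in B$ with $\A[g]\ne0$. Since $\deg\A[g]\le NQm^3<q^3-N$, some admissible $\beta$ is not a root of $\A[g]$. Then $\Phi_{\underline z}(J_\beta g)\le\bar S-2QN$, whereas $\Phi_{\underline z}(0)\ge\bar S-\Delta\ge\bar S-QN$.
\end{IEEEproof}

\subsection{From Approximate Periods to a Linear Quotient}

The received profile is therefore close to a translate of a nonconstant function that the decoder can simulate. The amount of translation is the unknown vector $J_\beta g$. Matching the two profiles determines this vector up to the approximate periods of the function. These periods need not form a subspace, but sums of a few of them cannot fill $G$. The next theorem shows that this suffices.

Write $k\T$ for the set of sums of $k$ elements of $\T$. A \emph{quotient} of $G$ is a surjective $GF(2)$-linear map $\Pi$ defined on $G$.

\begin{thm}\label{thm:quotient}
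For every $\alpha\in(0,1)$ there are $c_1>0$ and a deterministic algorithm with the following property for large $N$. Its input is a binary space $G$ with $\dim G\le N$ and a set $\T\subseteq G$ with $0\in\T$ and $\lfloor N^\alpha\rfloor\T\ne G$. In time $2^{O(\dim G)}N^{O(1)}$ it returns a quotient $\Pi$ with
\[
\rk\Pi\ge1,\qquad \log|\Pi(\T)|\le N^{-c_1}\rk\Pi.
\]
\end{thm}
The proof is in Appendix~\ref{app:quotient}.

\section{Successive Subcode Decoding Algorithm}
\label{sec:alg}

\subsection{The Generic Algorithm}

The decoder is given in Algorithm~\ref{alg:main}. The list $\mathcal L$ holds representatives of cosets of the current subcode $B$. The norm $\|\cdot\|$ is the maximum absolute value over $G$.

\begin{algorithm}[h]
\begin{description}
\item[\textbf{Step1.}] Initialization: Quantize and garble the channel output to get $\underline y$. Set $B=\mathcal P$ and $\mathcal L=\{0\}$.

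\item[\textbf{Step2.}] Stopping Test: If $\bar v(B)<v_0$, go to Step7.

\item[\textbf{Step3.}] Reference Profile: Simulate a fresh noise word $\underline z'$. Find $\beta$ for which its profile satisfies \eqref{eq:osc}, and declare failure if there is none. Put $G=J_\beta(B)$ and $\Psi=\Phi_{\underline z'}$.

\item[\textbf{Step4.}] Quotient: Apply Theorem~\ref{thm:quotient} to $\T=\{t\in G:\|\Psi(\cdot+t)-\Psi\|\le4\Delta\}$ to get $\Pi$.

\item[\textbf{Step5.}] Matching: For each $f\in\mathcal L$, compute
\[
S_f=\{s\in G:\|\Phi_{\underline y\oplus f}(\cdot+s)-\Psi\|\le2\Delta\}.
\]
For each $w\in\Pi(S_f)$, choose one $b\in B$ with $\Pi J_\beta b=w$. The new list $\mathcal L$ consists of all the resulting sums $f+b$.

\item[\textbf{Step6.}] Iteration: Replace $B$ by $\{b\in B:\Pi J_\beta b=0\}$ and go to Step2.

\item[\textbf{Step7.}] Final Decision: At each garbled position, take the hard decision of the saved quantized output, ignoring outputs equal to $1/2$. Return a message in $\mathcal L+B$ that agrees with the largest number of these decisions. Declare failure if $\mathcal L$ is empty.
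\end{description}
\caption{Successive Subcode Decoding of Reed-Solomon Codes}
\label{alg:main}
\end{algorithm}

\subsection{Performance Analysis}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
\emph{1) Running time.} If $t\in\lfloor N^\alpha\rfloor\T$, the triangle inequality gives $\|\Psi(\cdot+t)-\Psi\|\le4N^\alpha\Delta<QN$. By \eqref{eq:osc}, some $t\in G$ violates this bound. So Theorem~\ref{thm:quotient} applies in Step4.

Each iteration lowers $\dim B$ by $\rk\Pi\ge1$, so there are at most $Km$ iterations. If $s,s'\in S_f$, then $s+s'\in\T$. Hence $S_f$ lies in a translate of $\T$, and Step5 multiplies the list size by at most $2^{N^{-c_1}\rk\Pi}$. The ranks sum to at most $Km$. With Lemma~\ref{lem:small}, the number of candidates in Step7 satisfies
\begin{equation}\label{eq:list}
\log|\mathcal L+B|\le mN^{1-c_1}+N^{1-c_2}.
\end{equation}
Each iteration costs $2^{O(Qm^4)}$ per list element. The total time is at most $\exp(N^{1-c})$ for any fixed $c<\min\{c_1,c_2,5\alpha\}$.

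\emph{2) The message stays in the list.} Let $g$ be the message and $\underline z=\underline y\oplus g$, a noise word. The subcode at the start of an iteration depends only on earlier reference words. It is thus independent of $\underline z$ and of the current $\underline z'$. By Lemma~\ref{lem:typical}, except with probability $2Km\exp(-N^{1-5\alpha})$, both words are typical for $B$ in every iteration. In that case Step3 never fails, and $\|\Phi_{\underline z}-\Psi\|\le2\Delta$ whichever $\beta$ is chosen.

Suppose $g=f+b$ with $f\in\mathcal L$ and $b\in B$, as is true initially. Then $\underline y\oplus f=\underline z\oplus b$, and Lemma~\ref{lem:profile} gives
\[
\Phi_{\underline y\oplus f}(\cdot+J_\beta b)=\Phi_{\underline z}.
\]
Thus $J_\beta b\in S_f$, and $g\in\mathcal L+B$ still holds after Step6.

\emph{3) The final decision.} Condition on $\underline y$ and the reference words, which fixes $\mathcal L+B$. The positions are then garbled independently, each with conditional probability at least $\delta_0/A$. The saved values at garbled positions are independent outputs of the quantized channel.

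For one such output, let $\xi$ be $1$, $-1$ or $0$ according as its hard decision is right, wrong or ignored. Since $h<1$, the quantized output is not always $1/2$, and so $\mathbb E\xi>0$. Choose constants $t,b_0>0$ with $\mathbb Ee^{-t\xi}=1-b_0$. A wrong candidate differs from $g$ in at least $N-K+1$ bits. By the Chernoff bound, it ties with or beats $g$ with probability at most
\[
(1-b_0\delta_0/A)^{N-K+1}=e^{-\Omega(N)}.
\]
By \eqref{eq:list}, the union bound over all candidates is still $e^{-\Omega(N)}$. The total error probability is at most $2Km\exp(-N^{1-5\alpha})+e^{-\Omega(N)}\le\exp(-N^{1-\varepsilon})$.
\end{IEEEproof}

\subsection{Discussions}

The theorem does not extend to arbitrary symbol-level channels. Let $m$ be even and $N=q$, and consider the channel that reveals each symbol modulo the subfield $GF(\sqrt q)$. Its capacity is $m/2$ bits per symbol. For $K\approx RN$, the messages with all values in the subfield form a space of dimension about $R^2N$ over that subfield (compare \cite{gr}), and the channel cannot tell them apart. Thus no positive rate is achievable. A BMS channel avoids this obstruction because every binary subspace of dimension $v$ has an information set, which leaves only about $(1-C)v$ bits of uncertainty. This is the property used in \eqref{eq:meanscore}.

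The result is asymptotic. Exhaustive search takes time $2^{\Theta(N\log N)}$, so the saving in the exponent is a power of $N$. However, $c$ is small and $N_0$ is large, and no improvement is claimed at lengths such as $N=255$.

\section{Conclusion}
\label{sec:concl}

Every RS code of nearly full length over $GF(2^m)$ achieves the capacity of every BMS channel, in any bases, with a decoder that runs in time $\exp(N^{1-c})$. Two questions remain open. The first is whether polynomial time suffices at a fixed positive rate and a fixed noise level. The second is whether codes of length $q^\theta$, with $\theta<1$ fixed, always achieve capacity. Theorem~\ref{thm:main} guarantees them only the rates in \eqref{eq:rate}.

\appendices

\section{Proof of Lemma~\ref{lem:small}}
\label{app:small}

Put $\delta=(1-R)/2$ and $v=\lceil v_0/\delta\rceil$. Call $j$ \emph{good} if $v_j\le v$. At least $(1-\delta)N\ge K+\delta N$ positions are good. Choose $L$ with $\delta N/4<2^L\le\delta N/2$.

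For $0\le l\le L-v+1$ and an integer $t$, let $\mathcal W_l(t)$ be the $\F$-space of tuples $(P_l,\dots,P_L)$ such that
\begin{itemize}
\item $P_i\in\F[X^{2^i}]$ and $\deg P_i<2^iK+t$ for every $i$;
\item for every good $j$, the vector $(P_i(\gamma_j))_i$ lies in the $\F$-span of $\{(x^{2^i})_i:x\in V_j\}$.
\end{itemize}
Write $w_l(t)=\dim\mathcal W_l(t)$. If $x_1,\dots,x_{v_j}$ is a binary basis of $V_j$, then the Moore matrix $(x_k^{2^i})$ is nonsingular for any $v_j$ consecutive values of $i$. This has two consequences.

First, $\dim_{GF(2)}B\le w_0(2^L)$. Indeed, for a binary basis $g_1,g_2,\dots$ of $B$, the tuples $(g_k^{2^i})_{0\le i\le L}$ lie in $\mathcal W_0(2^L)$. By the Moore property, an $\F$-linear relation among them gives the same relation among the binary coordinate vectors of $(g_k(\gamma_j))_{j\text{ good}}$. These vectors are independent over $GF(2)$, hence over $\F$.

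Second:

($*$) If $t\le2^l\delta N$ and $v$ consecutive entries of an element of $\mathcal W_l(t)$ are zero, then the element is zero.

To see this, note that every $P_i$ then vanishes at all good positions. It has degree less than $K+\delta N$ in $X^{2^i}$, and the points $\gamma_j^{2^i}$ are distinct.

Let $Z=X^{2^L}$. Both $\mathcal W_l(t)$ and $Z\mathcal W_l(t)$ lie in $\mathcal W_l(t+2^L)$, and their intersection is $Z\mathcal W_l(t-2^L)$. Hence $w_l$ is convex on the multiples of $2^L$.

Put $t_l=2^{l+L}$ and $b=2^v\lceil4/\delta\rceil$. Then $bt_l\ge2^{l+v}N$, so the first $v$ entries of any element of $\mathcal W_l(-bt_l)$ are zero. By ($*$), $w_l(-bt_l)=0$. Convexity now gives
\[
w_l(2t_l)\ge\frac{b+2}{b+1}\,w_l(t_l).
\]
For $l\le L-v$, we have $2t_l=t_{l+1}\le2^l\delta N$. By ($*$), deleting $P_l$ embeds $\mathcal W_l(t_{l+1})$ in $\mathcal W_{l+1}(t_{l+1})$. Finally, for $l=L-v+1$, a tuple in $\mathcal W_l(t_l)$ has $v$ entries, each with at most $K+2^L\le N$ coefficients. Therefore
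\[
\dim_{GF(2)}B\le vN\Bigl(\frac{b+1}{b+2}\Bigr)^{L-v+1}\le N^{1-c_2}
\]
for a constant $c_2>0$.

\section{Proof of Theorem~\ref{thm:quotient}}
\label{app:quotient}

We need to find large subspaces in sumsets with $N^\alpha$ summands, for arbitrarily small $\alpha$. The recent Bogolyubov-Ruzsa bounds of \cite{hkl,prs} have codimension quadratic in the logarithm of the inverse density, which is too large here. A version with a fixed power of that logarithm as the number of summands is sketched in \cite{ggmt}. We recall that an improvement to an arbitrarily small power has been attributed to Ko\'sciuszko and Schoen, and we claim no priority for that sumset statement.

We derive the algorithmic form that we need from two cited results. The argument uses the sums, fibres and endgame of \cite{ggmt}. Lowering a constant by induction, as in Lemma~\ref{lem:boot}, is modeled on the work of Cohen and Zakharov \cite{cz} on sets of moderate doubling.

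\subsection{Two Cited Results}

All random variables here take finitely many values, and $G$ is a binary space of dimension $\nu$. The entropic Ruzsa distance is
\[
\mathrm d[X;Y]=\Ent(X'+Y')-\tfrac12\Ent(X)-\tfrac12\Ent(Y),
\]
where $X',Y'$ are independent copies of $X,Y$. Write $\mathrm d[T]=\mathrm d[T;T]$. The following statements are from \cite{ggmt}; the second goes back to Tao \cite{tao}.

\emph{Entropic PFR.} For every $G$-valued $T$ there is a subspace $H$ with $\mathrm d[T;U_H]\le6\,\mathrm d[T]$, where $U_H$ is uniform on $H$.

\emph{Entropic Balog-Szemer\'edi-Gowers.} For jointly distributed $G$-valued $U,V$, the mean of $\mathrm d[(U|U+V=w);(V|U+V=w)]$, with $w$ distributed as $U+V$, is at most
\[
3\,\mathbf I(U;V)+2\Ent(U+V)-\Ent(U)-\Ent(V).
\]

Let $\Pi$ be the quotient with kernel $H$. Then $2\,\mathrm d[T;U_H]=\Ent(\Pi T)+(\dim H-\Ent(T|\Pi T))$, and both terms are nonnegative. So the subspace in entropic PFR satisfies
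\begin{equation}\label{eq:pfr}
\dim H\ge\Ent(T)-12\,\mathrm d[T],\qquad \Ent(T|\Pi T)\ge\dim H-12\,\mathrm d[T].
\end{equation}

\subsection{Decay of the Entropy Deficiency}

A \emph{source} on $G$ is a pair $\X=(X|Y)$, where $X$ is $G$-valued and $Y$ is side information. Its \emph{deficiency} is $D(\X)=\nu-\Ent(X|Y)$. We identify sources that differ by adding a function of $Y$ to $X$. From two independent copies of $\X$, form the sum and fibre sources
\[
\X^s=(X_1+X_2\,|\,Y_1,Y_2),\qquad \X^f=(X_1\,|\,X_1+X_2,Y_1,Y_2).
\]
Then $D(\X^s)\le D(\X)$ and $D(\X^s)+D(\X^f)=2D(\X)$.

For a quotient $\Pi$ with linear right inverse $\sigma$, put
\[
\Pi\X=(\Pi X\,|\,Y),\qquad \X_\Pi=(X+\sigma\Pi X\,|\,Y,\Pi X).
\]
The second is a source on $\ker\Pi$, and $D(\X)=D(\Pi\X)+D(\X_\Pi)$. A quotient $\Pi'$ of $\ker\Pi$ combines with $\Pi$ into the quotient $\Pi''x=(\Pi x,\Pi'(x+\sigma\Pi x))$ of $G$. The ranks add, and
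\begin{equation}\label{eq:combine}
D(\Pi''\X)=D(\Pi\X)+D(\Pi'\X_\Pi),\qquad \X_{\Pi''}=(\X_\Pi)_{\Pi'}.
\end{equation}
Expanding $\Ent(X_1+X_2,\Pi X_1|Y_1,Y_2)$ by the chain rule in two ways gives
\begin{equation}\label{eq:fibre}
D(\Pi\X^f)=2D(\Pi\X)+D((\X_\Pi)^s)-D(\X^s).
\end{equation}
Finally, for $\lambda>0$ define
\[
\rho_\lambda(\X)=\max_\Pi\bigl(D(\Pi\X)-\lambda\rk\Pi\bigr)\ge0.
\]

\begin{lem}\label{lem:endgame}
Let $I=D(\X^{ss})+D(\X^{fs})-2D(\X^s)$. Then $I\ge0$, and for $0<\lambda\le1$,
\[
D(\X^{ss})\le\rho_\lambda(\X)+2\lambda D(\X)+72I.
\]
\end{lem}
\begin{IEEEproof}
Take four independent copies of $\X$. Put $U=X_1+X_2$, $V=X_1+X_3$ and $Z=(X_1+X_2+X_3+X_4,Y_1,\dots,Y_4)$. The chain rule for $(X_1+X_3,X_2+X_4)$ gives
\[
D(\X^{ss})+\nu-\Ent(V|Z)=2D(\X^s).
\]
Also $D(\X^{fs})=\nu-\Ent(V|U,Z)$. Hence $I=\mathbf I(U;V|Z)\ge0$.

By symmetry, $U$, $V$ and $U+V$ have equal conditional entropies given $Z$. Let $T$ denote $U$ conditioned on a value of $(Z,U+V)$, and let $\mathbb E$ average over that value. Under this conditioning $V$ is a translate of $U$. The Balog-Szemer\'edi-Gowers inequality therefore gives $\mathbb E\,\mathrm d[T]\le3I$. Moreover,
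\[
\mathbb E(\nu-\Ent(T))=D(\X^{fs})\le2D(\X).
\]

For each $T$, choose $H$ and $\Pi$ as in \eqref{eq:pfr}. For a fresh copy $(X'|Y')$ of $\X$,
\[
\Ent(T+X'|Y')\ge\Ent(\Pi X'|Y')+\Ent(T|\Pi T).
\]
Using both parts of \eqref{eq:pfr},
\[
\nu-\Ent(T+X'|Y')\le D(\Pi\X)+12\,\mathrm d[T]\le\rho_\lambda(\X)+\lambda(\nu-\Ent(T))+24\,\mathrm d[T].
\]
The mean of the left side is at least $\nu-\Ent(X_1+X_2+X'|Y_1,Y_2,Y')$, which is at least $D(\X^{ss})$. Averaging proves the lemma.
\end{IEEEproof}

\begin{lem}\label{lem:boot}
For every $a\in(0,1]$ there is $\lambda\in(0,1]$ such that every source satisfies
\begin{equation}\label{eq:boot}
D(\X^s)\le aD(\X)+\rho_\lambda(\X)/\lambda.
\end{equation}
Consequently, every source has a quotient $\Pi$ with $\rk\Pi\le D(\X)/\lambda$ and $D((\X_\Pi)^s)\le aD(\X)$.
\end{lem}
\begin{IEEEproof}
Inequality \eqref{eq:boot} holds for $a=1$. We show that if it holds for $a$, then it holds for $a-t$, where $t=a^2/300$, with a smaller $\lambda$. The resulting values of $a$ tend to zero.

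Decreasing $\lambda$ preserves \eqref{eq:boot}, so assume $\lambda\le a^2/8$. Put $\lambda'=t\lambda^2/9$. Suppose that a source with $D=D(\X)$ satisfies
\[
D(\X^s)>(a-t)D+\rho_{\lambda'}(\X)/\lambda'.
\]
Then $D>0$ and $\rho_{\lambda'}(\X)\le\lambda'D$. Choose $\Pi$ to maximize $D((\X_\Pi)^s)-(\lambda/2)\rk\Pi$, and put $\V=\X_\Pi$. Comparison with the zero quotient gives
\[
D(\V^s)\ge(a-t)D,\qquad D(\V)\le D,\qquad \rk\Pi\le2D/\lambda.
\]

Let $\Pi'$ be any quotient of $\ker\Pi$, of rank $k$. By \eqref{eq:combine},
\[
D(\Pi'\V^s)\le D(\Pi'\V)\le\lambda'D+\lambda'(2D/\lambda+k)\le t\lambda D/3+\lambda k/4.
\]
Maximality of $\Pi$ gives $D((\V_{\Pi'})^s)-D(\V^s)\le\lambda k/2$. So \eqref{eq:fibre} yields $D(\Pi'\V^f)\le2t\lambda D/3+\lambda k$. Thus
\[
\rho_\lambda(\V),\ \rho_\lambda(\V^s)\le t\lambda D/3,\qquad \rho_\lambda(\V^f)\le2t\lambda D/3.
\]
Applying \eqref{eq:boot} to $\V^s$ and $\V^f$,
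\[
D(\V^{ss})\le aD(\V^s)+tD/3,\qquad D(\V^{fs})\le aD(\V^f)+2tD/3.
\]
Hence the quantity $I$ of Lemma~\ref{lem:endgame}, for the source $\V$, is at most $2aD+tD-2(a-t)D=3tD$. Since $I\ge0$,
\[
D(\V^{ss})\ge2D(\V^s)-D(\V^{fs})\ge(2+a)D(\V^s)-2aD-tD\ge(a^2-4t)D.
\]
But Lemma~\ref{lem:endgame} gives $D(\V^{ss})\le(a^2/4+217t)D$. Together these force $3a^2/4\le221t$, which is false.

For the last claim, choose $\Pi$ attaining $\rho_\lambda(\X)$. Then $\lambda\rk\Pi\le D(\X)$, and $\rho_\lambda(\X_\Pi)=0$ by \eqref{eq:combine}. Apply \eqref{eq:boot} to $\X_\Pi$.
\end{IEEEproof}

\subsection{Nearly Invariant Subspaces}

Let $\TV$ denote the total variation distance between the distributions of two random variables.

\begin{lem}\label{lem:invariant}
For every $\zeta\in(0,1]$ there is $C_0$ with the following property. Let $1\le\nu\le N$, $0<\eta\le1$, and let $X$ be $G$-valued with $\Ent(X)>\eta\nu$. Let $S$ be a sum of $k\ge C_0\eta^{-C_0}N^\zeta$ independent copies of $X$. Then $\TV(S,S+x)\le1/(2N)$ for all $x$ in some subspace of dimension at least $\Ent(X)/2$.
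\end{lem}
\begin{IEEEproof}
Take $a=2^{-3/\zeta}$, let $\lambda$ be as in Lemma~\ref{lem:boot}, and put $\delta=\lambda/72$. Let $s_i$ be the entropy of a sum of $2^i$ copies of $X$. Take the least $i$ with $s_{i+1}\le(1+\delta)s_i$. Since $s_i\le\nu$, we have $(1+\delta)^i\le1/\eta$.

Let $T$ be the sum of $2^i$ copies, and put $s=s_i\ge\Ent(X)$. Then $\mathrm d[T]\le\delta s$. By \eqref{eq:pfr}, there is a subspace $H$ of dimension at least $5s/6$ such that $T$, given its coset modulo $H$, is a source on $H$ of deficiency $D_0\le\lambda s/6\le N$.

Apply the last claim of Lemma~\ref{lem:boot} $\ell=\lceil(\zeta/3)\log(8N^3)\rceil$ times, each time passing from $\X$ to $(\X_\Pi)^s$. The result is a source on a subspace $H_0\subseteq H$ of codimension at most $2D_0/\lambda\le s/3$. Thus $\dim H_0\ge s/2$. The deficiency of this source is at most $a^\ell D_0\le1/(8N^2)$.

Up to a function of the side information, the variable of this source is a sum $S_0$ of $2^{i+\ell}$ copies of $X$. By Pinsker's and Jensen's inequalities, the conditional law of $S_0$ is on average within $1/(4N)$ of the uniform law on a coset of $H_0$. Therefore $\TV(S_0,S_0+x)\le1/(2N)$ for all $x\in H_0$. Further independent summands cannot increase this distance, and $2^{i+\ell}\le4\eta^{-1/\log(1+\delta)}N^\zeta$.
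\end{IEEEproof}

\subsection{Finding the Quotient}

Take $\zeta=\alpha/2$ and $C_0$ from Lemma~\ref{lem:invariant}. Fix $c_1>0$ with $(C_0+1)c_1<\alpha/4$, and set
\[
\eta=1/\lceil N^{c_1}\rceil,\qquad k=\lceil C_0\eta^{-C_0}N^\zeta\rceil,\qquad t_0=\lfloor2\eta^{-1}\ln N\rfloor+1.
\]
For large $N$ we have $2kt_0\le\lfloor N^\alpha\rfloor$.

Start with $H=\{0\}$ and repeat the following round. Let $\bar\T$ be the image of $\T$ in $G/H$, and let $\nu=\dim(G/H)$. If $\log|\bar\T|\le\eta\nu$, return the quotient $G\to G/H$. Otherwise compute the law of the sum $S$ of $k$ independent uniform elements of $\bar\T$. Enlarge $H$ by the preimage of
\[
H'=\operatorname{span}\{x\in G/H:\TV(S,S+x)\le1/(2N)\}.
\]

By Lemma~\ref{lem:invariant}, $\dim H'\ge\eta\nu/2$. Each $x\in H'$ is a sum of at most $N$ of the spanning elements, so $\TV(S,S+x)\le1/2$. The supports of $S$ and $S+x$ therefore meet, which shows that $H'\subseteq2k\bar\T$. By induction, after $t$ enlargements,
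\[
H\subseteq2kt\,\T,\qquad \dim(G/H)\le(1-\eta/2)^tN.
\]
Since $0\in\T$ and $\lfloor N^\alpha\rfloor\T\ne G$, the first relation gives $H\ne G$ for $t\le t_0$. The second would give $H=G$ at $t=t_0$. So the algorithm returns earlier, with a quotient of positive rank and the required image size. Each round consists of exact convolutions, comparisons and linear algebra on $G/H$, and takes time $2^{O(\dim G)}N^{O(1)}$. This proves Theorem~\ref{thm:quotient}.

\end{document}
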